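\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbG}{{\mathbb G}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\sHom}{{\mathcal H}om}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}
\newcommand{\tensor}{\otimes}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{propn}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{question}{Question}
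\begin{document}

\title[Integral Hodge classes on moduli of bundles]
{Integral Hodge classes on Moduli of Bundles over a general Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the integral Hodge conjecture, in all codimensions, for the
moduli spaces of stable vector bundles and of stable Higgs bundles of
coprime rank and degree on a very general curve, and for all powers of
its Jacobian. This removes the denominators from results of
Balaji--King--Newstead and Biswas--Narasimhan. In every genus there are
curves over the rational numbers for which the same holds, and for which
the moduli spaces of vector bundles satisfy the integral Tate conjecture
at every prime.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be a subfield of $\bbC$ and $X$ a smooth projective variety over
$k$. We write $\HH^i(X)$ for $\HH^i(X(\bbC),\bbZ)$, and $\Hdg^p(X)$ for
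the group of classes in $\HH^{2p}(X)$ of type $(p,p)$. Cycles,
correspondences and Chow motives always have integer coefficients. We say
that $X$ satisfies the \emph{integral Hodge conjecture over $k$} if the
cycle map
\[ \CH^p(X)\to\Hdg^p(X) \]
is onto for every $p$. This implies the same statement over $\bbC$.

The integral Hodge conjecture is false in general~\cite{AH}, and one
would like to know for which varieties it holds. Engel, de Gaay Fortman
and Schreieder~\cite{EGFS} have shown that it fails for a very general
principally polarised abelian variety of dimension at least four. In the
other direction, Beckmann and de Gaay Fortman~\cite{BG} have proved it
for one-cycles on products of Jacobians.

Let $C$ be a smooth projective geometrically connected curve of genus
$g\geq 2$ over $k$, with a $k$-point $o$. Its Jacobian is denoted by $J$
and its symmetric powers by $C^{(m)}$. For coprime integers $n>0$ and
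$d$, let $M(n,d)$ be the moduli space of stable bundles of rank $n$ and
degree $d$ on $C$. If $L$ is a line bundle of degree $d$, let $M(n,L)$ be
the subvariety of bundles with determinant $L$. These are smooth
projective varieties which carry universal bundles. We call a principally
polarised abelian variety $A$ \emph{Hodge general} if its Hodge group is
the whole symplectic group of $\HH^1(A)\tensor\bbQ$. The Jacobian of a
very general curve has this property.

\begin{question}
Do $M(n,d)$ and $M(n,L)$ satisfy the integral Hodge conjecture when $J$
is Hodge general?
\end{question}

With rational coefficients the conjecture was proved for the general
curve by Balaji, King and Newstead~\cite{BKN} in rank two, and by Biswas
and Narasimhan~\cite{BN} in every rank; see also del
Ba\~no~\cite{delBano} and Arapura~\cite{Arapura}. Rationally one may
express everything in terms of divisors on powers of $C$, but this
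introduces factorials as denominators. We know of no earlier integral
result that covers all ranks and codimensions. We show here that the
answer to the question is yes.

Section~1 deals with powers of an abelian variety. A lemma on the minors
of a symmetric matrix leads to the following statement.

\begin{propn}\label{Powers}
Let $(A,\theta)$ be a principally polarised abelian variety over $k$ on
which every $\theta^i/i!$ is the class of a cycle over $k$; this holds
for $A=J$. Then every class in $\HH^*(A^r)$ that is invariant under
$\Sp(\HH^1(A)\tensor\bbQ)$ is the class of a cycle over $k$. If $A$ is
also Hodge general, all powers of $A$ therefore satisfy the integral
Hodge conjecture over $k$.
\end{propn}

In Section~2 we reduce the moduli spaces to powers of $J$, without
inverting any prime. We also treat the moduli space $\calH(n,d)$ of
stable Higgs bundles on $C_{\bbC}$. It is not compact, but its cohomology
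is pure, so the integral Hodge conjecture can be stated for it as above.
The corresponding reduction for $\calH(n,d)$ with rational coefficients
is due to Hoskins and Pepin Lehalleur~\cite{HPL}.

\begin{thm}\label{Main}
Let $X$ be a finite product of varieties of the form $J$, $C^{(m)}$,
$M(n,d)$ or $M(n,L)$, where the parameters may vary with the factor.
\begin{enumerate}
\item For every $C$, the Chow motive of $X$ is a direct summand of a
  finite sum of Tate twists of motives of powers of $J$, and the
  K\"unneth components of the diagonal of $X$ are classes of cycles.
\item If $J$ is Hodge general, $X$ satisfies the integral Hodge
  conjecture over $k$.
\item If $J$ is Hodge general, $\calH(n,d)$ satisfies the integral Hodge
  conjecture over $\bbC$ for all coprime $n$ and $d$.
\end{enumerate}
\end{thm}

We do not decide the integral Hodge conjecture for curves with a smaller
Hodge group, nor do we treat ranks and degrees with a common factor. On
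the other hand, the hypothesis on $J$ does not require transcendental
parameters.

\begin{cor}\label{Rational}
Let $g\geq2$. For all monic $f\in\bbQ[x]$ of degree $2g+1$ outside a thin
set, the following holds for the curve $y^2=f(x)$. Every $X$ as in
Theorem~{\rm\ref{Main}} satisfies the integral Hodge conjecture over
$\bbQ$, and the map
\[
 \CH^p(X)\tensor\bbZ_l\to
 \HH^{2p}_{\text{\rm\'et}}(X_{\overline{\bbQ}},\bbZ_l(p))^{G}
\]
is onto for all $p$, all primes $l$ and all open subgroups $G$ of
$\Gal(\overline{\bbQ}/\bbQ)$.
\end{cor}

\section{Powers of an Abelian variety}

Let $x=(x_{ab})$ be the generic symmetric $r\times r$ matrix, and
$\bbZ[x]$ the polynomial ring in its entries $x_{ab}$, $a\leq b$. For
subsets $I,I'$ of $\{1,\dots,r\}$ of equal size, $[I|I']$ denotes the
minor with rows $I$ and columns $I'$. The empty minor is $1$. A product
$[I_1|I_1']\cdots[I_t|I_t']$ of non-empty minors is \emph{standard} if
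$I_1,I_1',\dots,I_t,I_t'$ are, in this order, the columns of a
semistandard Young tableau. De Concini and Procesi~\cite[\S5]{DP} proved
that the standard products, including the empty one, form a $\bbZ$-basis
of $\bbZ[x]$.

\begin{lemma}\label{Minors}
Let $P_g\subset\bbZ[x]$ be the subgroup generated by all products of at
most $g$ minors. Then $\bbZ[x]/P_g$ is torsion-free.
\end{lemma}
\begin{proof}
As a representation of $\GL_r$ one has the classical decomposition
$\bbQ[x]=\bigoplus_\lambda S_{2\lambda}(\bbQ^r)$, where $\lambda$ runs
over the partitions with at most $r$ parts and $S_{2\lambda}$ is the
Schur functor. The subspace $P_g\tensor\bbQ$ is a subrepresentation. An
index occurs in a minor at most once as a row and once as a column, so
all coordinates of the weights of $P_g\tensor\bbQ$ are at most $2g$.
Hence
\[
 P_g\tensor\bbQ\subset\bigoplus_{\lambda_1\leq g}S_{2\lambda}(\bbQ^r).
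\]
The dimension of the right side is the number of semistandard tableaux
with entries in $\{1,\dots,r\}$ and of some shape $2\lambda$ with
$\lambda_1\leq g$. This is the number of standard products with at most
$g$ factors. These products lie in $P_g$ and are independent, so they
form a basis of $P_g\tensor\bbQ$. As they are part of a $\bbZ$-basis of
$\bbZ[x]$, they generate $\bbZ[x]\cap(P_g\tensor\bbQ)$. This group is
therefore $P_g$.
\end{proof}

Now let $(A,\theta)$ be principally polarised of dimension $g$. Choose a
basis $e_1,f_1,\dots,e_g,f_g$ of $\HH^1(A)$ with $\theta=\sum e_if_i$.
Let $p_a:A^r\to A$ be the projections, and put $e_{i,a}=p_a^*e_i$ and
$f_{i,a}=p_a^*f_i$. The ring $\Lambda=\HH^*(A^r)$ is the exterior algebra
on these classes. For $a<b$ set
\[
 \theta_{aa}=p_a^*\theta,\qquad
 \theta_{ab}=(p_a+p_b)^*\theta-p_a^*\theta-p_b^*\theta
            =\sum_i(e_{i,a}f_{i,b}+e_{i,b}f_{i,a}).
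\]
The next lemma is an integral form of the first fundamental theorem for
the symplectic group. It belongs to the Howe duality of Adamovich and
Rybnikov~\cite{AR}; we give a direct proof.

\begin{lemma}\label{Invariants}
The group of $\Sp$-invariant classes in $\Lambda$ is generated by the
classes
\[
 \theta^{[\nu]}=\prod_{a\leq b}\frac{\theta_{ab}^{\nu_{ab}}}{\nu_{ab}!},
 \qquad \nu_{ab}\geq0 .
\]
\end{lemma}
\begin{proof}
Consider the finite sum
\[
 E=\sum_\nu\theta^{[\nu]}x^\nu
  =\exp\Bigl(\sum_{a\leq b}x_{ab}\theta_{ab}\Bigr)
  =\prod_{i=1}^g\exp\Bigl(\sum_{a,b}x_{ab}\,e_{i,a}f_{i,b}\Bigr).
\]
The classes $e_{i,a}f_{i,b}$ commute and have square zero. The $i$-th
factor is thus
\[
 \prod_{a,b}(1+x_{ab}\,e_{i,a}f_{i,b})
 =\sum_{|I|=|I'|}\pm[I|I']\,e_{i,I}f_{i,I'},
\]
where $e_{i,I}$ is the ordered product of the $e_{i,a}$ for $a\in I$, and
likewise for $f_{i,I'}$. So $E$ lies in $\Lambda\tensor R$, where $R$ is
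the group of integral polynomials of degree at most $gr$. Moreover its
non-zero coefficients in the monomial basis of $\Lambda$ are, up to sign,
exactly the products of $g$ possibly empty minors.

The tensor $E$ defines two maps of free abelian groups of finite rank,
$\Lambda^\vee\to R$ and $R^\vee\to\Lambda$, which are transposes of each
other. The first has image $P_g$, so by Lemma~\ref{Minors} all its
non-zero elementary divisors are $1$. The same is then true of the
second. Its image is the group $\Lambda'$ generated by the
$\theta^{[\nu]}$, and so $\Lambda/\Lambda'$ is torsion-free.

Over $\bbQ$, the symplectic invariants of a tensor power are spanned by
products of copies of the invariant $2$-tensor. The algebra
$\Lambda\tensor\bbQ$ is a quotient of the tensor algebra on
$\HH^1(A^r)\tensor\bbQ$, so by complete reducibility its invariants are
generated by the $\theta_{ab}$. An invariant class of $\Lambda$ thus lies
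in $\Lambda\cap(\Lambda'\tensor\bbQ)=\Lambda'$.
\end{proof}

Suppose now that the classes $\theta^i/i!$ come from cycles over $k$.
Then so do $\exp(\theta)$ and $\exp(-\theta)$, and hence so does
\[
 \exp(\theta_{ab})=(p_a+p_b)^*\exp(\theta)\cdot
       p_a^*\exp(-\theta)\cdot p_b^*\exp(-\theta)\qquad(a<b).
\]
Taking homogeneous parts and multiplying, we find that every
$\theta^{[\nu]}$ is the class of a cycle over $k$. For $A=J$ the
hypothesis is Poincar\'e's formula: $\theta^i/i!$ is the class of the
image of $C^{(g-i)}$ under $D\mapsto D-(g-i)o$. Finally, the Hodge
classes on $A^r$ are the invariants of the Hodge group. With
Lemma~\ref{Invariants}, this proves Proposition~\ref{Powers}.

\begin{cor}
Let $(A,\theta)$ be a Hodge general complex abelian variety of dimension
$g$. All powers of $A$ satisfy the integral Hodge conjecture if and only
if $\theta^{g-1}/(g-1)!$ is the class of a cycle.
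\end{cor}
\begin{proof}
The condition is clearly necessary. By \cite[Theorem~1.1]{BG} it implies
that every $\theta^i/i!$ is the class of a cycle, so
Proposition~\ref{Powers} applies.
\end{proof}

\section{The Moduli spaces}

We write $h(X)$ for the Chow motive of a smooth projective variety $X$,
and call $X$ \emph{of Jacobian type} if $h(X)$ is a direct summand of a
finite sum of Tate twists of motives $h(J^r)$, $r\geq0$. This property
passes to products and to projectivised vector bundles. It passes from
$Y$ to $X$ if there are a morphism $s:X\to Y$ and a cycle $Z$ on
$Y\times X$ with
\begin{equation}\label{Retract}
 (s\times\id)^*Z=\Delta_X\quad\text{in }\CH^*(X\times X),
\end{equation}
since this says that $Z\circ s=\id$. We shall also use the following
theorem of Bia{\l}ynicki-Birula, Hesselink and Karpenko (see
\cite[\S3]{Brosnan}): if $\bbG_m$ acts on a smooth projective variety $Y$
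over $k$, then $h(Y)$ is a direct sum of Tate twists of the motives of
the components of the fixed locus.

The first step is Dold's splitting of symmetric products, which was
applied to Chow groups by Collino~\cite{Collino}.

\begin{lemma}\label{Sym}
Every symmetric power $C^{(m)}$ is of Jacobian type.
\end{lemma}
\begin{proof}
Take $N\geq\max(m,2g-1)$. Then $C^{(N)}$ is a projectivised vector bundle
over $J$. Let $s:C^{(m)}\to C^{(N)}$ be the map $D\mapsto D+(N-m)o$. For
$0\leq j\leq m$ let $T_j$ be the finite correspondence
\[
 C^{(N)}\longleftarrow C^{(j)}\times C^{(N-j)}\longrightarrow C^{(m)},
\]
in which the left arrow is addition and the right arrow is
$(D,D')\mapsto D+(m-j)o$. The left arrow is finite and flat. The
pull-back of $T_j$ to $C^N$ is a sum of graphs, one for each subset of
$\{1,\dots,N\}$ with $j$ elements. On a geometric point we thus have
\[
 T_j(y_1+\dots+y_N)=\sum_{|I|=j}\Bigl[\sum_{i\in I}y_i+(m-j)o\Bigr].
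\]
Let $\sigma_j$ be the correspondence from $C^{(m)}$ to itself defined in
the same way with $N$ replaced by $m$; note that $\sigma_m=\id$.
Evaluating at a geometric generic point of $C^{(m)}$ gives
\[ T_j\circ s=\sum_{i\leq j}\binom{N-m}{j-i}\sigma_i . \]
This system is triangular with ones on the diagonal. So some integral
combination $Z$ of the $T_j$ satisfies $Z\circ s=\sigma_m=\id$.
\end{proof}

Let $D$ be a multiple of $o$, and let $Q(n,D,m)$ be the Quot scheme of
subsheaves $E\subset\calO_C(D)^{\oplus n}$ with a quotient of finite
length $m$. It is projective, and it is smooth because the obstruction
group $\HH^1(C,E^\vee\tensor(\calO_C(D)^{\oplus n}/E))$ vanishes. For a
line bundle $L$ of degree $d=n\deg D-m$, let $Q_L(n,D,m)$ be the fibre
over $L$ of the determinant map $\delta:Q(n,D,m)\to\Pic^d(C)$. The use of
these varieties, with their torus action, to study moduli of bundles goes
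back to Bifet, Ghione and Letizia~\cite{BGL}.

\begin{lemma}\label{Quot}
The variety $Q(n,D,m)$ is of Jacobian type. If $m>n(2g-2)$, then
$Q_L(n,D,m)$ is smooth and of Jacobian type.
\end{lemma}
\begin{proof}
Let $\bbG_m$ act on the summands of $\calO_C(D)^{\oplus n}$ with distinct
weights. The fixed subsheaves are the sums $\bigoplus\calO_C(D-D_i)$ with
$D_i$ effective. The components of the fixed locus are therefore the
products
\[
 F=C^{(m_1)}\times\dots\times C^{(m_n)},\qquad m_1+\dots+m_n=m,
\]
and the first assertion follows from Lemma~\ref{Sym}.

Let $m>n(2g-2)$. For each $F$ there is an index $i$ with $m_i\geq2g-1$,
so the restriction of $\delta$ to $F$ is smooth. In particular the
differential of $\delta$ is onto at every fixed point. The locus where it
is not onto is closed and invariant under $\bbG_m$. Having no fixed
point, it is empty. So $Q_L(n,D,m)$ is smooth. Its intersection with $F$
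is a projectivised vector bundle over $\prod_{j\neq i}C^{(m_j)}$, whose
fibres are the complete linear systems of the non-special bundles
$L^{-1}(nD-\sum_{j\neq i}D_j)$. We conclude as before.
\end{proof}

The next lemma maps a whole family of bundles to a Quot scheme. No finite
cover of the base is needed, and so no denominator appears.

\begin{lemma}\label{Embed}
Let $X$ be a projective variety over $k$, and $U$ a vector bundle on
$X\times C$ of rank $n$ and of degree $d$ on the fibres over $X$. If
$\deg D$ is large, there are a very ample line bundle $H$ on $X$ and a
morphism
\[ s:X\to Q(n,D,n\deg D-d) \]
under which the universal subsheaf pulls back to $U\tensor H^{-1}$.
\end{lemma}
\begin{proof}
Choose distinct geometric points $y_1,\dots,y_t$ of $C$ with $t>\dim X$.
For $\deg D$ large, the bundle $U_a^\vee(D-\sum y_j)$ has no $\HH^1$ for
any geometric point $a$ of $X$. The direct image $W$ of $U^\vee(D)$ on
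$X$ is then a vector bundle, and the fibre of $W^{\oplus n}$ at $a$ is
the space of maps $\phi:U_a\to\calO_C(D)^{\oplus n}$. The values of
$\phi$ at $y_1,\dots,y_t$ can be prescribed arbitrarily. If $\phi$ is not
injective, its determinant vanishes at all these points. The
non-injective maps thus form a closed cone in $W^{\oplus n}$, of
codimension at least $t$ in each fibre.

Choose $H$ so that $W\tensor H$ is globally generated. As $t>\dim X$, a
general section of $W^{\oplus n}\tensor H$ misses the corresponding cone,
and as $k$ is infinite there is such a section over $k$. It is a map
$U\tensor H^{-1}\to\calO(D)^{\oplus n}$ that is injective on each curve
$a\times C$. Its cokernel is therefore flat over $X$, and defines $s$.
\end{proof}

\begin{propn}\label{Moduli}
The varieties $M(n,d)$ and $M(n,L)$ are of Jacobian type.
\end{propn}
\begin{proof}
Let $X$ be one of them, and apply Lemma~\ref{Embed} to a universal
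bundle, with $m=n\deg D-d>n(2g-2)$. We get $s:X\to Y$, where $Y$ is
$Q(n,D,m)$ or $Q_L(n,D,m)$ respectively. The image of $s$ lies in the
open set $Y^\circ$ of stable subsheaves, and the classifying map
$\pi:Y^\circ\to X$ satisfies $\pi\circ s=\id$. Let $Z$ be the closure in
$Y\times X$ of the graph of $\pi$. The class $(s\times\id)^*Z$ depends
only on the restriction of $Z$ to $Y^\circ\times X$, so \eqref{Retract}
holds. Now apply Lemma~\ref{Quot}.
\end{proof}

So every $X$ in Theorem~\ref{Main} is of Jacobian type. For any variety
$X$ of Jacobian type, algebraic correspondences over $k$ give maps
\begin{equation}\label{Split}
 \HH^*(X)\xrightarrow{\ \alpha_j\ }\HH^{*-2c_j}(J^{r_j})
 \xrightarrow{\ \beta_j\ }\HH^*(X),
 \qquad \sum_j\beta_j\alpha_j=\id .
\end{equation}
In particular $\HH^*(X)$ is torsion-free. The K\"unneth projectors
$\pi_i$ of $J^r$ are invariant classes on $J^{2r}$, so they are classes
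of cycles by Proposition~\ref{Powers}. The $i$-th K\"unneth projector of
$X$ is $\sum_j\beta_j\pi_{i-2c_j}\alpha_j$, which proves part~(1) of the
theorem. Let $J$ be Hodge general and $\xi\in\Hdg^p(X)$. Each
$\alpha_j(\xi)$ is an integral Hodge class, so it is the class of a cycle
over $k$ by Proposition~\ref{Powers}. The same is then true of
$\xi=\sum\beta_j\alpha_j(\xi)$. This proves part~(2), in fact for every
variety of Jacobian type.

We turn to Higgs bundles, and take $k=\bbC$. The variety
$\calH=\calH(n,d)$ is smooth and quasi-projective, and carries a
universal Higgs bundle. The group $\bbG_m$ acts by scaling the Higgs
field. The fixed locus is projective, and every orbit has a limit as
$t\to0$ (see \cite{Nitsure}, and \cite{HPL} for a summary). To treat the
fixed locus we use the formula for the diagonal of Ellingsrud--Str\o mme
and Beauville~\cite{Beauville}.

\begin{lemma}\label{Fixed}
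Every component $X$ of the fixed locus in $\calH$ is of Jacobian type.
\end{lemma}
\begin{proof}
Let $(U,\Phi)$ be the universal Higgs bundle on $X\times C$. The families
$(U,\Phi)$ and $(U,t\Phi)$ over $\bbG_m\times X$ differ by a line bundle
on $\bbG_m\times X$. This bundle is trivial on $1\times X$, hence
trivial. So there is an isomorphism $\gamma_t$ between the two families
with $\gamma_1=\id$. The scalar $\gamma_{tt'}(\gamma_t\gamma_{t'})^{-1}$
is a unit on $\bbG_m^2\times X$ which equals $1$ when $t=1$ or $t'=1$, so
it is $1$. Thus $\gamma$ defines a grading $U=\bigoplus U_i$, and $\Phi$
maps $U_i$ to $U_{i+1}\tensor K_C$.

For $a,b\in X$ and $w\in\bbZ$, the commutator with the Higgs fields gives
a complex on $C$ in degrees $0$ and $1$,
\[
 \calC^w_{a,b}:\quad\bigoplus_i\sHom(U_{i,a},U_{i+w,b})\longrightarrow
 \bigoplus_i\sHom(U_{i,a},U_{i+w+1,b})\tensor K_C .
\]
Its $\bbH^0$ consists of the maps of Higgs bundles of degree $w$. By
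stability this is zero, unless $a=b$ and $w=0$, when it is $\bbC$. Serre
duality identifies the dual of $\bbH^2(\calC^0_{a,b})$ with
$\bbH^0(\calC^{-1}_{b,a})=0$. The space $\bbH^1(\calC^0_{a,a})$ is the
invariant part of the tangent space of $\calH$ at $a$, so it has
dimension $\dim X$.

The derived direct image of $\calC^0$ on $X\times X$ is therefore
represented by a map of vector bundles $u:P^0\to P^1$, and
$\rk P^1-\rk P^0+1=\dim X$. The map $u$ is injective off the diagonal,
and its rank drops by exactly one on the diagonal. Over the scheme
$\Delta'$ defined by the maximal minors, the kernel of $u$ is thus a line
subbundle. It gives an isomorphism, up to a twist by this line bundle,
between the two families of Higgs bundles over $\Delta'$. So the two
projections agree on $\Delta'$, and $\Delta'=\Delta_X$ as a scheme. This
has the expected codimension, and the Porteous formula gives
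\[ \Delta_X=c_{\dim X}(P^1-P^0)\quad\text{in }\CH^*(X\times X). \]

Let $U_i'$ and $U_i''$ be the two pull-backs of $U_i$ to
$X\times X\times C$, and $q$ the projection to $X\times X$. In $K$-theory
we have
\[
 P^1-P^0=\sum_i q_!\bigl(U_i'^{\,\vee}\tensor
                 (U''_{i+1}\tensor K_C-U''_i)\bigr).
\]
Apply Lemma~\ref{Embed} to each non-zero $U_i$. We obtain maps from $X$
to Quot schemes $Q_i$, and embeddings of $X$ in projective spaces
$\bbP^{N_i}$ by line bundles $H_i$. Together they give a morphism
$s:X\to Y=\prod_i(Q_i\times\bbP^{N_i})$ such that each $U_i$ is pulled
back from a bundle on $Y\times C$. By base change, $P^1-P^0$ is then
pulled back from $K_0(Y\times X)$. Taking Chern classes we get
\eqref{Retract}, and $Y$ is of Jacobian type by Lemma~\ref{Quot}.
\end{proof}

Let $X_j$ be the components of the fixed locus, and $W_j$ the set of
points of $\calH$ whose limit lies in $X_j$. By
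Bia{\l}ynicki-Birula's theorem, $W_j\to X_j$ is a fibration in affine
spaces, and the indices can be ordered so that each
$Z_j=W_1\cup\dots\cup W_j$ is closed in $\calH$ (see
\cite[Appendix~A]{HPL}). Let $\Gamma_j\subset Z_j\times X_j$ be the
closure of the graph of $W_j\to X_j$. It is proper over $Z_j$, so it
defines a map from $\HH^*(X_j)$ to the integral Borel--Moore homology of
$Z_j$. Composed with restriction to the open set $W_j$, this map is an
isomorphism onto the Borel--Moore homology of $W_j$. The localisation
sequences of the pairs $(Z_j,Z_{j-1})$ therefore split. By induction on
$j$ and Poincar\'e duality, the $\Gamma_j$ induce an isomorphism of
integral Hodge structures
\[
 \bigoplus_j\HH^{i-2c_j}(X_j)(-c_j)\longrightarrow\HH^i(\calH),
 \qquad c_j=\dim\calH-\dim W_j ,
\]
which takes classes of cycles to classes of cycles. If $J$ is Hodge
general, each $X_j$ satisfies the integral Hodge conjecture by
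Lemma~\ref{Fixed}. Hence so does $\calH$, and the proof of
Theorem~\ref{Main} is complete.

It remains to find Hodge general Jacobians over $\bbQ$. For this we use
the following consequence of the Hilbert irreducibility theorem; see
\cite[\S10.6]{Serre} and \cite{Terasoma}, and also \cite[\S2]{GGP} for a
short account of the argument.

\begin{lemma}[Serre, Terasoma]\label{Hilbert}
Let $T$ be a non-empty open subset of $\bbA^N_{\bbQ}$, and $\rho$ a
continuous $l$-adic representation of its \'etale fundamental group. For
all $t\in T(\bbQ)$ outside a thin set, a decomposition group at $t$ has
the same image under $\rho$ as the whole group.
\end{lemma}

Let $T$ be the space of monic separable polynomials $f$ of degree $2g+1$.
The smooth projective curve $y^2=f(x)$ has a rational point at infinity.
By A'Campo~\cite{ACampo}, the monodromy group of this family has finite
index in $\Sp_{2g}(\bbZ)$. Fix a prime $l_0$. By Lemma~\ref{Hilbert}, for
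$f$ outside a thin set the Galois image on the $l_0$-adic Tate module of
$J$ is Zariski dense in $\GSp_{2g}$. Deligne~\cite{Deligne} showed that
an open subgroup of this image lies in the Mumford--Tate group. So $J$ is
Hodge general, and Theorem~\ref{Main} gives the first assertion of
Corollary~\ref{Rational}.

We also see that $J$ satisfies the Mumford--Tate conjecture at $l_0$. By
Larsen and Pink~\cite[Theorem~4.3]{LP} it then does so at every prime
$l$. Hence the $G$-invariant classes in
$\HH^{2p}_{\text{\'et}}(J^r_{\overline{\bbQ}},\bbZ_l(p))$ lie in
$\Hdg^p(J^r)\tensor\bbQ_l$. As $\Hdg^p(J^r)$ is a direct summand of
$\HH^{2p}(J^r)$, they lie in $\Hdg^p(J^r)\tensor\bbZ_l$. By
Proposition~\ref{Powers} they are $\bbZ_l$-combinations of classes of
cycles over $\bbQ$. The correspondences in \eqref{Split} are defined over
$\bbQ$, so they commute with $G$ and carry this conclusion over to $X$.
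This establishes Corollary~\ref{Rational}.

\end{document}
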